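# Sullivan's dimension formula for Anosov groups and the dimension of Furstenberg measures on flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limit set of a Zariski dense Anosov subgroup of any semisimple Lie group has Hausdorff and box dimension equal to its Falconer (affinity) exponent. The same formula gives the Hausdorff dimension of the conical limit set of any Zariski dense uniformly regular discrete subgroup. We deduce this from a theorem on random walks. For every finitely supported Zariski dense walk on a simple Lie group, the stationary measure on every flag variety has dimension equal to its Lyapunov dimension. No separation or discreteness is assumed there.

## 1. Introduction

### 1.1. Results

Let $G=\prod G_i$ be a connected semisimple Lie group with trivial centre and noncompact simple factors $G_i$. (Centres and compact factors act trivially on flag varieties.) Fix a maximal compact subgroup $K$, a closed Weyl chamber $\mathfrak a^+\subset\mathfrak a$ with simple roots $\Delta$, and the Cartan projection $\kappa:G\to\mathfrak a^+$.

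For nonempty $\theta\subset\Delta$, give $\mathcal F_\theta=G/P_\theta$ a Riemannian metric and put $d_\theta=\dim\mathcal F_\theta$. Let $\Phi_\theta$ be the set of positive roots outside the span of $\Delta\setminus\theta$. For $a\in\mathfrak a^+$, list the numbers $\beta(a)$, $\beta\in\Phi_\theta$, each repeated $\dim\mathfrak g_\beta$ times, as $\chi_1(a)\le\dots\le\chi_{d_\theta}(a)$. Set
$$F_r(a)=\chi_1(a)+\dots+\chi_{j-1}(a)+(r-j+1)\chi_j(a),\qquad r\in[j-1,j].$$
The *Falconer exponent* of a discrete subgroup $\Gamma<G$ is
$$\delta_\theta(\Gamma)=\inf\Big\{r\in[0,d_\theta]:\sum_{\gamma\in\Gamma}e^{-F_r(\kappa(\gamma))}<\infty\Big\},\qquad\inf\emptyset=d_\theta .$$

The group $\Gamma$ is *uniformly $\theta$-regular* if there are $c,C>0$ with $\alpha(\kappa(\gamma))\ge c|\kappa(\gamma)|-C$ for all $\alpha\in\theta$ and $\gamma\in\Gamma$. It is *$\theta$-Anosov* if it is finitely generated and this holds with word length in place of $|\kappa(\gamma)|$. Anosov groups, their subgroups, and all discrete groups in rank one are uniformly regular.

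Define the shadows
$$\mathcal O_R(\gamma)=\{kP_\theta: k\in K,\ d_{G/K}(\gamma K,ke^{\mathfrak a^+}K)\le R\}.$$
The *conical limit set* $\Lambda^{\rm con}_\theta$ consists of the points that, for some $R$, lie in $\mathcal O_R(\gamma)$ for infinitely many $\gamma\in\Gamma$. For Anosov groups it is the whole limit set $\Lambda_\theta$ [KLP].

**Theorem A.** *If $\Gamma<G$ is discrete, Zariski dense and uniformly $\theta$-regular, then $\dim_H\Lambda_\theta^{\rm con}=\delta_\theta(\Gamma)$. If $\Gamma$ is moreover $\theta$-Anosov, then*
$$\dim_H\Lambda_\theta=\dim_B\Lambda_\theta=\delta_\theta(\Gamma).$$

Here are three special cases.

* For every $d$, the limit set in $\mathbb P(\mathbb R^d)$ of a Zariski dense projective Anosov subgroup of $\mathrm{SL}_d(\mathbb R)$ has dimension equal to its affinity exponent.
* The limit set of any strongly irreducible projective Anosov group is an Anosov limit set in a flag variety of its Zariski closure [GW]. Theorem A computes its dimension using the roots of that closure.
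* Let $\Gamma<\mathrm{PU}(n,1)$, $n\ge2$, be discrete and Zariski dense, with critical exponent $\delta$ for curvature in $[-4,-1]$. Its conical limit set has Hausdorff dimension $\min\{\delta,\,n-1+\delta/2\}$ in the round sphere.

Now let $\mu$ be a finitely supported probability measure whose support generates a Zariski dense subgroup of $G$. Let $\lambda$ be its Lyapunov vector and $\nu_\theta$ its stationary measure on $\mathcal F_\theta$. Let $h_\mu$ and $h_i$ be its Furstenberg entropies on the full flag varieties of $G$ and $G_i$. Put
$$h_{\min}=\min_ih_i,\qquad \mathrm{Ly}_\theta(h)=\max\{r\in[0,d_\theta]:F_r(\lambda)\le h\}.$$

**Theorem B.** *For every $\theta$,*
$$\mathrm{Ly}_\theta(h_{\min})\le\dim\nu_\theta\le\mathrm{Ly}_\theta(h_\mu).$$
*In particular, if $G$ is simple, then $\dim\nu_\theta=\mathrm{Ly}_\theta(h_\mu)$.*

If $\mu$ is supported on a discrete subgroup, $h_\mu$ is the random walk entropy $\lim H(\mu^{*n})/n$ [L, K]. For nondiscrete groups we make no claim comparing these two entropies.

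### 1.2. Previous work

In real hyperbolic space, Theorem A is due to Sullivan [Su] and Bishop–Jones [BJ]. For Anosov subgroups of $\mathrm{SL}_d(\mathbb R)$, the upper bound is due to Pozzetti–Sambarino–Wienhard [PSW2] and Ledrappier–Lessa [LL2]. Equality was known in the following situations.

* Under conformality assumptions on the action on the limit set: see [PSW1], Pozzetti–Sambarino [PS] and Yao [Y].
* For certain Lipschitz limit sets [PSW2, St], and for certain complex hyperbolic Schottky groups [D].
* For irreducible Anosov groups acting on $\mathbb P(\mathbb R^3)$, by Li–Pan–Xu [LPX], using the variational principle of [JLPX].

The general equality is proposed in [LL2] and recorded as open in [Y, St].

For measures, Rapaport [R] and Ledrappier–Lessa [LL1] proved exact dimensionality and the Lyapunov upper bound on projective spaces and on flag varieties of $\mathrm{SL}_d(\mathbb R)$. Dimension formulas were known on projective lines [HS, RR], for Hitchin groups [LL1], and on $\mathbb P(\mathbb R^3)$ under exponential separation [LPX].

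Li–Pan–Zhang [LPZ] recently proved the analogous formulas for contracting affine systems on $\mathbb R^d$ with Zariski dense linear parts. Like them, and following Wu [W], we exploit entropy carried by the fibres of a projection. We use neither their results nor an inverse theorem for entropy.

### 1.3. Method

In a moving chart, the walk acts by affine maps on a nilpotent group $N$. Theorem C below says, for simple $G$, that a projection $N\to N/L$ can lose entropy only if the entropy it retains is at least its volume contraction rate.

Take a counterexample $L$ of least entropy. A volume computation shows that $L$ is normal (§4). A reverse martingale then produces tangent measures of the projection, and minimality forces their translation symmetries to be discrete (§5). One can therefore locate a point in a second projection, at negligible entropy cost, by matching tangent measures. This is impossible if the fibres carry entropy (§6).

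The projections generalize those of [LL1]. The reverse martingale is inspired by Benoist–Quint's exponential drift [BQ1].

## 2. The walk in nilpotent coordinates

Let $P=MAN^+$ be the minimal parabolic subgroup, $\mathcal F=G/P$ and $o=eP$. Put $\mathfrak n=\bigoplus_{\beta>0}\mathfrak g_{-\beta}$, $N=\exp\mathfrak n$ and $N_i=N\cap G_i$. The map $x\mapsto xo$ identifies $N$ with a Zariski open subset of $\mathcal F$. The group $NA$ acts on $N$ by $(ze^a)\cdot x=ze^axe^{-a}$. The Iwasawa cocycle is defined by $gk\in Ke^{\sigma(g,ko)}N^+$.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and write $w_s=(g_1,\dots,g_s)$. We use the following known results. For the first three see [BQ2, Chapters 10 and 13].

* **(F1)** There is a unique stationary measure $\nu$ on $\mathcal F$, and it vanishes on proper algebraic subsets. It is the law of a Borel function $E=E(g_1,g_2,\dots)$ satisfying $E=g_1E(g_2,g_3,\dots)$.
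* **(F2)** The vector $\lambda=\iint\sigma\,d\mu\,d\nu$ lies in the interior of $\mathfrak a^+$. We have $\sigma(g_s\cdots g_1,z)/s\to\lambda$ almost surely, and in $L^1$ uniformly in $z$. Inverting $\mu$ changes $\lambda$ by the opposition involution.
* **(F3)** The variable $(\kappa(g_1\cdots g_s)-s\lambda)/\sqrt s$ converges in law to a nondegenerate Gaussian on $\mathfrak a$.
* **(F4)** The measure $\nu_\theta$ is exact dimensional. This is [R, Theorem 1.1], applied to a proximal irreducible representation that embeds $\mathcal F_\theta$ in a projective space.

We write $H$ for entropy and $I$ for mutual information. Thus $h_\mu=I(g_1;E)$ and $h_i=I(g_1;E^{(i)})$, where $E^{(i)}$ is the component of $E$ in the flag variety of $G_i$. If $g$ takes finitely many values, $H(g\mid Y)$ is upper semicontinuous under convergence in law of $(g,Y)$ in a Polish space. Spaces of closed subsets carry the compact Fell topology.

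Identify $K$ with $G/NA$. Given $k_0\in K$, put
$$k_s=g_s^{-1}\cdot k_{s-1},\qquad b_s=k_{s-1}^{-1}g_sk_s\in NA,\qquad B_s=b_1\cdots b_s\in Ne^{\sigma_s}.$$
The last relation defines $\sigma_s\in\mathfrak a$. Define $x_s\in N$ by $E(g_{s+1},g_{s+2},\dots)=k_sx_so$. Then
$$\Theta_s:=B_sx_s=x_0e^{\sigma_s},\qquad g_1\cdots g_s=k_0x_0e^{\sigma_s}x_s^{-1}k_s^{-1}.\tag{2.1}$$

Let $\mathbf P_k$ be the law of this process when $k_0=k$. By (F1) and compactness of $K$, the $x_s$ are tight, uniformly in $k$ and $s$. The increments of $\sigma_s$ are bounded. By (F2) for the inverse walk, $\sigma_s/s\to\lambda$ almost surely, and in $L^1$ uniformly in $k$. Hence $\sigma_s-\kappa(g_1\cdots g_s)$ is uniformly tight, by (2.1). Now (F3) gives
$$\sup_k\mathbf P_k\big(|\alpha(\sigma_s)|\le R\big)\longrightarrow0\qquad(0\ne\alpha\in\mathfrak a^*,\ R>0).\tag{2.2}$$

Fix an ergodic stationary measure $\bar\nu$ for the chain $(k_s)$, and put $\mathbf P=\int\mathbf P_k\,d\bar\nu(k)$. We work under $\mathbf P$ unless stated otherwise. The process $Y_s=(k_s,x_s,g_{s+1},g_{s+2},\dots)$ is then stationary and ergodic.

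Let $\mathcal L$ be the compact space of connected closed subgroups of $N$ normalized by $A$. For $L\in\mathcal L$ with Lie algebra $\mathfrak l$, put
$$h(L)=I(g_1;x_0L\mid k_0),\qquad T(L)=-\operatorname{tr}(\operatorname{ad}\lambda\mid\mathfrak n/\mathfrak l).$$
The function $h$ is lower semicontinuous, and $T$ is locally constant. Given $(k_0,w_s)$, the cosets $x_0L$ and $x_sL$ determine each other. The chain rule therefore gives
$$I(w_s;x_0L\mid k_0)=s\,h(L).\tag{2.3}$$

**Theorem C.** *For every $L\in\mathcal L$, $\ h(L)\ge\min\{h_{\min},T(L)\}$.*

We prove this in §§3–6.

## 3. An information inequality

Call $k$ *typical* if, $\mathbf P_k$-almost surely, the empirical distribution of $(Y_s)$ converges to the stationary law. Almost every $k$ is typical. Call a law $\mathbf Q$ *admissible* if $\mathbf Q\ll\mathbf P_k$ for some typical $k$.

In the next two lemmas, $n_m\to\infty$, and $s$ is uniform in $\{0,\dots,n_m-1\}$ and independent of everything else. The other random variables may involve auxiliary randomness.

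**Lemma 3.1.** *The following hold under $\mathbf P$ and under any admissible law.*

*(a) For $0\neq\alpha\in\mathfrak a^*$ and any real random variables $t_m$, we have $|\alpha(\sigma_s)-t_m|\to\infty$ in probability.*

*(b) Let $A$ act diagonalizably on a finite-dimensional space $V$, and let $Z_m\in\mathbb P(V)$ be random. Then every limit in law of $e^{-\sigma_s}Z_m$ is almost surely fixed by $A$.*

*Proof.* Consider the proportion of $s<n_m$ with $|\alpha(\sigma_s)-t_m|\le R$. Its square is at most the proportion of pairs $(s,s')$ with $|\alpha(\sigma_s-\sigma_{s'})|\le2R$. This tends to $0$ in probability by (2.2) and the Markov property, which proves (a). By (a), the logarithm of the ratio of the norms of any two nonzero weight components of $e^{-\sigma_s}Z_m$ diverges in probability. This proves (b). ∎

**Lemma 3.2.** *Work under an admissible law. Let $Z_m$ be random points of a compact metrizable $NA$-space. Suppose that $D_{m,s}=\Theta_s^{-1}Z_m$ converges in law to a point $D$ that is almost surely fixed by $A$. Then the stabilizer $N_D$ of $D$ in $N$ belongs to $\mathcal L$, and*
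$$\liminf_m\frac1{n_m}I(Z_m;w_{n_m})\ge\mathbf E\,h(N_D).$$

*Proof.* The group $N_D$ is closed and normalized by $A$. It is connected because conjugation by $e^{t\lambda}$ contracts $N$ to $e$.

Absolute continuity, martingale convergence of the density and Fatou's lemma give $H(w_n)\ge nH(\mu)-o(n)$. The pair $(Z_m,w_s)$ determines $k_s$ and $B_s^{-1}Z_m=x_sD_{m,s}$. By the chain rule,
$$\frac1{n_m}I(Z_m;w_{n_m})\ge H(\mu)-H(g_{s+1}\mid k_s,x_sD_{m,s})-o(1).\tag{3.1}$$

Pass to a subsequence along which $(Y_s,D_{m,s})$ converges in law to $(Y_0,D)$. Here $Y_0$ has the stationary law. The limit is invariant under the continuous map that advances time by one step. This map fixes $D$, since it acts on $D$ by an element of $A$. By ergodicity, $D$ is independent of $Y_0$.

The point $x_0D$ determines $D=\lim_{t\to\infty}e^{t\lambda}x_0D$, and hence determines $x_0N_D$. By upper semicontinuity, the upper limit of the conditional entropy in (3.1) is at most
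$$H(g_1\mid k_0,D,x_0N_D)=H(\mu)-\mathbf E\,h(N_D).\qquad∎$$

In applications we pass to subsequences, so it suffices to describe all limits in law of $D_{m,s}$.

## 4. A minimal counterexample is normal

Suppose Theorem C fails. Since $h$ is lower semicontinuous and $T$ is locally constant, $h$ attains a minimum $h_*<h_{\min}$ on $\{L:h(L)<T(L)\}$. Thus
$$h(L')\ge\min\{h_*,T(L')\}\qquad\text{for all }L'\in\mathcal L.\tag{4.1}$$
Call $L$ *extremal* if $h(L)=h_*<T(L)$. We have $h_*>0$. Otherwise (2.3) would make $x_0L$ a function of $k_0$ for some $L\neq N$, contrary to (F1).

### 4.1. Reduction to Zariski dense fibre measures

Call $L$ *full* if the conditional law of $x_0$ given $(k_0,x_0L)$ almost surely vanishes on all proper algebraic subsets of $x_0L$. The next argument is familiar from the theory of leafwise measures; compare [EK].

**Lemma 4.1.** *There is a full extremal subgroup.*

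*Proof.* A finite measure $\tau$ on $N$ is uniquely a countable sum of mutually singular measures $\tau_V$, where $\tau_V$ is carried by an irreducible algebraic set $V$ and vanishes on its proper algebraic subsets. To see this, remove the atoms, then the parts on curves, and so on.

Put $V_\tau(x)=V$ for $\tau_V$-almost every $x$. A polynomial vanishes on $V_\tau(x)$ exactly when its zero set has $\tau$-density one at $x$. So $V_\tau(x)$ can be chosen measurably in $(\tau,x)$. If $\tau'\ll\tau$, then $V_{\tau'}=V_\tau$ almost everywhere for $\tau'$.

Let $L$ be extremal, and let $\tau_s$ be the conditional law of $x_s$ given $(k_s,x_sL)$. Conditioning $\tau_0$ on $w_s$ gives $B_s\tau_s$, so $B_s\tau_s\ll\tau_0$. Therefore the stationary sequence $\Sigma_s=x_s^{-1}V_{\tau_s}(x_s)$ satisfies $\Sigma_s=e^{-\sigma_s}\cdot\Sigma_0$.

Apply Lemma 3.1(b) to the Plücker point of the space of polynomials of any given bounded degree vanishing on $\Sigma_0$. It follows that $\Sigma_0$ is $A$-invariant. By ergodicity it equals a constant $\Sigma\subset L$, which contains $e$.

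Each piece $\tau_V$ of $\tau_0$ thus satisfies $V=x\Sigma$ for $\tau_V$-almost every $x$. So the algebraic group $\{z:z\Sigma=\Sigma\}\subset\Sigma$ is Zariski dense in $\Sigma$. Hence $\Sigma\in\mathcal L$, and $\Sigma$ is full.

Given $(k_0,x_0L)$, the coset $x_0\Sigma$ takes countably many values. Number them measurably by $J\in\mathbb N$. By (2.3), for every $R$,
$$s\big(h(\Sigma)-h(L)\big)=I(w_s;J\mid k_0,x_0L)\le\log(R+1)+s\,\mathbf P(J>R)\log\#\operatorname{supp}\mu .$$
Hence $h(\Sigma)=h(L)$. Since $T(\Sigma)\ge T(L)$, the group $\Sigma$ is extremal. ∎

Until the end of §6, $L$ is full and extremal, and $T=T(L)$.

### 4.2. A blow-up lemma

The following is a variant of the blow-up theorem of Magnani–Vittone [MV].

**Lemma 4.2.** *Let $X\ni e$ be a closed submanifold of $N\times N$. Let $a_i\in A\times A$ satisfy $\operatorname{Ad}(a_i)\to0$ on $\mathfrak n\oplus\mathfrak n$, and let $\mathfrak v\subset\mathfrak n\oplus\mathfrak n$ be an $A\times A$-invariant subspace. Suppose that*
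$$\operatorname{Ad}(a_i^{-1})(q_i^{-1}T_{q_i}X)\to\mathfrak v\quad\text{whenever }X\ni q_i\to e.$$
*Then $\mathfrak v$ is a subalgebra, and $a_i^{-1}Xa_i\to\exp\mathfrak v$.*

*Proof.* Choose an invariant complement $\mathfrak w$ and use exponential coordinates $(v,w)\in\mathfrak v\oplus\mathfrak w$. By the formula for the differential of $\exp$, the left-invariant distribution generated by $\mathfrak v$ has the form $dw=\Psi(v,w)\,dv$ with $\Psi$ polynomial. The system is triangular: the equation for a coordinate of $w$ involves only coordinates of smaller root height. So along every ray in $\mathfrak v$ its solution exists for all time.

The hypothesis makes $T_eX$ complementary to $\mathfrak w$. Thus $X$ is a graph over $\mathfrak v$ near $e$. Consequently, in open sets exhausting $N\times N$, the manifolds $a_i^{-1}Xa_i$ are graphs of maps $f_i$ with $f_i(0)=0$. These satisfy $Df_i(v)=\Psi(v,f_i(v))+o(1)$, uniformly while $(v,f_i(v))$ stays bounded.

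By continuous dependence for differential equations along rays, the $f_i$ converge locally in $C^1$. The limit graph is an integral manifold of the distribution, of dimension $\dim\mathfrak v$. So $\mathfrak v$ is a subalgebra, and the graph is $\exp\mathfrak v$. ∎

### 4.3. Normality

**Proposition 4.3.** *The subgroup $L$ is normal in $N$.*

*Proof.* Let $X=\{(\tilde z,z):\tilde z^{-1}z\in L\}$. At a point with $\tilde z^{-1}z=l$, its left-trivialized tangent space is the kernel of
$$\mathfrak n\oplus\mathfrak n\to\mathfrak n/\mathfrak l,\qquad(\tilde v,v)\mapsto v-\operatorname{Ad}(l^{-1})\tilde v .$$
Let $\omega(l)$ be the pullback of a fixed volume form under this map. Decompose it into weight components,
$$\omega(l)\circ\operatorname{Ad}(e^{\tilde a},e^a)=\sum_{(\tilde\alpha,\alpha)\in\mathcal W}e^{-\tilde\alpha(\tilde a)-\alpha(a)}\,\omega_{\tilde\alpha,\alpha}(l),\tag{4.2}$$
keeping only those components that do not vanish identically on $L$. Each is polynomial in $l$. Put
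$$f(t)=\min_{\mathcal W}\big(\tilde\alpha(\lambda)+t\,\alpha(\lambda)\big).$$

Let $-\beta_1,\dots,-\beta_q$ be the weights of $\mathfrak n/\mathfrak l$, and put $\alpha_L=\sum\beta_i$, so that $\alpha_L(\lambda)=T$. Every $\tilde\alpha$ and every $\alpha$ is a partial sum of the $\beta_i$. The pairs $(0,\alpha_L)$ and $(\alpha_L,0)$ occur, and the latter is the only pair with $\alpha=0$. Hence $f(0)=0$, $0\le f'\le T$, and $f(c)=T$ for some large integer $c$.

Fix a typical $k$ for which the fullness property holds. Take two trajectories with law $\mathbf P_k$, one marked with tildes, that have the same coset $\tilde x_0L=x_0L$ and are conditionally independent given it. By fullness, almost surely no component in (4.2) vanishes at $l=\tilde x_0^{-1}x_0$.

We apply Lemma 3.2 with $n_m=cm$ to the closed sets $Z_m=(\tilde B_m^{-1},e)\cdot X$, where $NA$ acts on the second coordinate. By (2.1),
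$$D_{m,s}=(\tilde x_m,e)\cdot(e^{-\tilde\sigma_m},e^{-\sigma_s})\cdot\big((\tilde x_0,x_0)^{-1}X\big).$$

Take $(\tilde a,a)=(\tilde\sigma_m,\sigma_s)$ in (4.2). The difference between any two exponents diverges in probability. This follows from Lemma 3.1(a) when their $\alpha$'s differ, and from (2.2) otherwise. So one term dominates all the others by a factor tending to infinity. By the law of large numbers, its weight satisfies $\alpha(\lambda)=f'(s/m)$ with probability tending to one.

Write $s=\lfloor mt\rfloor$ with $t$ uniform in $[0,c)$, and pass to a subsequence along which these assertions hold almost surely. The dominant term is nonzero at $l$, so it also dominates at points tending to $l$. Its kernel is $A\times A$-invariant, hence of the form $\mathfrak l_1\oplus\mathfrak l_2$. Thus Lemma 4.2 applies along each set of indices $m$ with the same dominant weight.

Since $\tilde x_m$ is tight, every limit in law of $D_{m,s}$ has the form $zL_1\times L_2$ with $T(L_2)=f'(t)$. Its stabilizer is $L_2$. Lemma 3.2 and (4.1) give
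$$\liminf_m\frac1mI(Z_m;w_{cm})\ge\int_0^c\min\{h_*,f'(t)\}\,dt.$$
Conditional independence gives $I(Z_m;w_{cm})\le I(\tilde w_m;\tilde x_0L)$. The average of the right side over $k$ is $mh_*$. By Fatou's lemma,
$$h_*\ge\int_0^c\min\{h_*,f'\}\,dt\ge\frac{h_*}T\int_0^cf'\,dt=h_* .$$
Since $0<h_*<T$, equality forces $f'\in\{0,T\}$ almost everywhere. As $f$ is concave, $f(1)=T$.

Suppose that some $\operatorname{Ad}(l^{-1})$, $l\in L$, acts nontrivially on $\mathfrak n/\mathfrak l$. In a weight basis it then has a nonzero entry $(i,j)$ with $\beta_i(\lambda)>\beta_j(\lambda)$. Up to sign, this entry is the coefficient of $d\tilde v_j\wedge\bigwedge_{i'\ne i}dv_{i'}$ in $\omega(l)$. So $(\beta_j,\alpha_L-\beta_i)\in\mathcal W$ and $f(1)<T$, a contradiction. Hence $[\mathfrak l,\mathfrak n]\subset\mathfrak l$. ∎

## 5. Tangent measures have discrete symmetry groups

### 5.1. Entropy in the quotient

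Put $\bar N=N/L$ and $S=\bar N\rtimes A$, and let $\pi:S\to\mathfrak a$ be the natural homomorphism. Write $\bar x_s=x_sL$. In §§5–6, $b_s$, $B_s$ and $\Theta_s$ also denote their images in $S$.

Fix a left-invariant Riemannian distance $d$ on $S$. Fix a Borel partition of $S$ into cells of diameter at most $4$, each containing an open unit ball. Let $[Y]$ denote the cell of $Y$. Volume growth is at most exponential, so
$$H([Y]\mid\mathcal A)\le C\big(1+\mathbf E\,d(Y,\hat Y)\big)\quad\text{whenever $\hat Y$ is $\mathcal A$-measurable.}\tag{5.1}$$
In particular, left translation of $Y$ by an $\mathcal A$-measurable element changes $H([Y]\mid\mathcal A)$ by $O(1)$.

We first check that $\mathbf E\,d(e,\bar x_0)<\infty$. Bounded increments and uniform positive drift give $\mathbf E\,e^{-t\beta(\sigma_s)}\le Ce^{-cs}$ for small $t>0$ and all positive roots $\beta$. By (2.1), the $N$-part of $B_s$ tends to $x_0$ in probability. So for a left-invariant Riemannian distance $d_N$ on $N$,
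$$d_N(e,x_0)\le C\sum_s\max_\beta e^{-\beta(\sigma_s)}.$$
The right side has a finite moment of some positive order. Conjugating by $e^{t\lambda}$ for suitable $t$ shows that $d(e,\bar x_0)\le C\log(2+d_N(e,x_0))$. This proves the claim.

Put $c_s=[\Theta_s]$. All error terms $o(n)$ below are uniform in $s$. The law of large numbers and (5.1) give
$$\mathbf E\,d(\Theta_{s+n},\Theta_se^{n\lambda})=o(n),\qquad H(c_s\mid c_{s+n})=o(n),\qquad H(c_{s+n}\mid c_s,\bar x_0)=o(n).\tag{5.2}$$
For the second estimate, note that right multiplication by $e^{-n\lambda}$ sends cells to sets of bounded diameter.

Also, $H(c_s\mid k_0,w_s)=O(1)$ because $\Theta_s=B_s\bar x_s$, and $H(c_s\mid\bar x_0)=o(s)$. With (2.3), this yields
$$H(c_s\mid k_0)\le sh_*+o(s).\tag{5.3}$$

For a probability measure $q$ on $S$, let $Y$ have law $q$ and define
$$\mathcal E(q)=\liminf_{m\to\infty}\frac1mH([Ye^{m\lambda}]).$$
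This is invariant under left translation of $q$. By concavity and Fatou's lemma, $\mathcal E$ of a mixture is at least the average of $\mathcal E$.

Call $q$ *admissible* if it is a left translate of the law of $\bar x_0$ under an admissible law. For $v\in\mathfrak n/\mathfrak l$, put $q^v=\int_0^1e^{tv}q\,dt$.

**Lemma 5.1.** *There is $c_*>0$ such that $\mathcal E(q)\ge h_*$ and $\mathcal E(q^v)\ge h_*+c_*$ for all admissible $q$ and all $v\ne0$.*

*Proof.* After conjugating $v$, we may assume that $q$ is the law of $\bar x_0$. Let $Y=e^{tv}\bar x_0$, where $t$ is independent and uniform in $[0,1]$. Put $w=\operatorname{Ad}(\bar x_0^{-1})v$. Let $b$ be the largest value of $\beta(\lambda)$ for which $w$ has a nonzero component of weight $-\beta$.

The cell $[Ye^{m\lambda}]$ determines a point $z_m=Ye^{m\lambda}u_me^{-m\lambda}$ with $u_m\in\bar N$ bounded. Let $Z_m\subset N$ be the preimage of $e^{\mathbb Rv}z_m$, and let $n_m=\lfloor(1-\varepsilon)m\rfloor$. Then $D_{m,s}$ is the preimage of
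$$\exp\big(\mathbb R\operatorname{Ad}(e^{-\sigma_s})w\big)\cdot\big(e^{m\lambda-\sigma_s}u_me^{\sigma_s-m\lambda}\big).$$
The second factor tends to $e$ in probability. By Lemma 3.1(b) and the law of large numbers, every limit is a subgroup $L'\in\mathcal L$ with $T(L')=T-b$. Lemma 3.2 and (4.1) give
$$I([Ye^{m\lambda}];w_{n_m})\ge(1-\varepsilon)m\,\mathbf E\min\{h_*,T-b\}-o(m).$$

Now condition on the trajectory. Two values $t,t'$ give the same cell only if $(t-t')\operatorname{Ad}(e^{-m\lambda})w$ is bounded. So each cell has conditional probability $O(e^{-mb})$, with a constant depending on $w$. By Fatou's lemma,
$$H([Ye^{m\lambda}]\mid w_{n_m})\ge m\,\mathbf Eb-o(m).$$

Add the two estimates and let $\varepsilon\to0$. We get $\mathcal E(q^v)\ge\mathbf E\min\{h_*+b,T\}$. This proves the second assertion, since $b\ge\min_{\beta>0}\beta(\lambda)>0$ and $T>h_*$. For the first, take $v=0$, so that the limit of $D_{m,s}$ is $L$. ∎

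### 5.2. Tangent measures

Let $\rho=ce^{-C_0d(e,\cdot)}$ be a probability density for left Haar measure on $S$, with $C_0$ large enough that it has a finite first moment. Note that $\rho(g^{-1})=\rho(g)$. Let $U\in S$ be independent of the walk, with $U^{-1}$ of density $\rho$. We regard
$$O_s=\Theta_sU^{-1}$$
as a noisy observation of $\Theta_s$.

Extend the stationary process to negative times, and put $\Theta^{(\ell)}=b_{-\ell+1}\cdots b_0\bar x_0$. Let $\mathcal G_\ell$ be the $\sigma$-algebra generated by $(k_j,g_j)_{j\le-\ell}$ and $\Theta^{(\ell)}U^{-1}$. Since $\Theta^{(\ell+1)}=b_{-\ell}\Theta^{(\ell)}$, these decrease to a $\sigma$-algebra $\mathcal G_\infty$.

Let $\Pi_\ell$ be the conditional law of $U$ given $\mathcal G_\ell$. By reverse martingale convergence, $\Pi_\ell\to\Pi_\infty$ weakly, almost surely. If $q_{k,\ell}$ is the law of $\Theta_\ell$ under $\mathbf P_k$, Bayes' formula reads
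$$\rho^{-1}\Pi_\ell\ \propto\ U(\Theta^{(\ell)})^{-1}q_{k_{-\ell},\ell}\qquad(\ell<\infty).\tag{5.4}$$
Here $\rho^{-1}=1/\rho$, and group elements act on measures by left translation. Thus $\rho^{-1}\Pi_\infty$ is a tangent measure of the projection, seen from a randomly displaced point.

**Proposition 5.2.** *Almost surely, the closed group of those $u\in\bar N$ that send $\rho^{-1}\Pi_\infty$ to a multiple of itself is discrete.*

*Proof.* By stationarity, the Markov property, (5.1) and (5.2),
$$\begin{aligned}H([Ue^{n\lambda}]\mid\mathcal G_s)&=H([Ue^{n\lambda}]\mid k_0,O_s)\\&\le H(c_{s+n}\mid k_0,c_s)+o(n)\\&=H(c_{s+n}\mid k_0)-H(c_s\mid k_0)+o(n).\end{aligned}$$
The inequality uses $O_sU=\Theta_s$ and $H(c_s\mid O_s)=O(1)$.

As $s\to\infty$, the left side increases to $H([Ue^{n\lambda}]\mid\mathcal G_\infty)$. Average over $s=0,n,2n,\dots$ and use (5.3). This shows that the limit is at most $nh_*+o(n)$. By Fatou's lemma, $\mathbf E\,\mathcal E(\Pi_\infty)\le h_*$.

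By (5.4), $\Pi_0$ is admissible. So $\Pi_\infty=\mathbf E[\Pi_0\mid\mathcal G_\infty]$ is almost surely a mixture of admissible measures. The same is then true of every probability measure $q\ll\Pi_\infty$. Lemma 5.1 gives
$$\mathcal E(q)\ge h_*,\qquad\mathcal E(q^v)\ge h_*+c_*\qquad(q\ll\Pi_\infty,\ v\neq0).$$
In particular, $\mathcal E(\Pi_\infty)=h_*$ almost surely.

Suppose the group in the statement is not discrete. It then contains a one-parameter subgroup $e^{\mathbb Rv}$. Let $q$ be the normalized restriction of $\Pi_\infty$ to a compact set of positive measure. Then $q^v\le C\Pi_\infty$ for some $C$. So $\Pi_\infty=\eta q^v+(1-\eta)q'$ with $\eta>0$ and $q'\ll\Pi_\infty$. This gives $\mathcal E(\Pi_\infty)\ge h_*+\eta c_*$, a contradiction. ∎

## 6. Comparing two projections

Partition $K$ into finitely many sets of diameter at most $\varepsilon$. Let $k_0,k_0'$ each have law $\bar\nu$, lie in the same set, and be conditionally independent given that set. Drive both chains by the same independent sequence $(g_j)$. Primes mark the objects built from $k_0'$. Put
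$$\mathcal A=\sigma(k_0,k_0',\bar x_0),\qquad r(\varepsilon)=\liminf_{m\to\infty}\frac1mH(c_m'\mid\mathcal A).$$

**Lemma 6.1.** *We have $r(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* **Step 1: the two chains stay close.** Write $k_0'x_0'=k_0x_0p$. Then $p\in P$, and $p\to e$ in probability as $\varepsilon\to0$. By (2.1),
$$k_s'x_s'e^{\sigma_s-\sigma_s'}=k_sx_s\,(e^{-\sigma_s}pe^{\sigma_s}).$$
The last factor tends to $e$ in probability, uniformly in $s$, because $\inf_s\beta(\sigma_s)>-\infty$ almost surely for $\beta>0$. The $x_s$ are tight, and the decomposition $G=KNA$ is continuous. So $k_s^{-1}k_s'\to e$ and $\sigma_s-\sigma_s'\to0$ in probability, uniformly in $s$.

**Step 2: the two observations have the same tangent measure.** Let $U'$ be an independent copy of $U$, and put $O_s'=\Theta_s'U'^{-1}$. Let $u,u'$ be the $\bar N$-parts of $U,U'$. Let $\Pi^s$ be the conditional law of $U$ given $(k_0,O_s)$, and $\Pi'^s$ that of $U'$ given $(k_0',O_s')$. The variable
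$$\Xi_s=\big(\Pi^s,\ \Pi'^s,\ \pi(O_s)-\pi(O_s'),\ u\big)$$
is determined by $\mathcal A,O_s,O_s'$. For $u$, this follows from $UA=O_s^{-1}\bar x_0A$.

We claim that, as $s\to\infty$ and $\varepsilon\to0$, the pair $(\Xi_s,u')$ converges in law to $(\Xi,u')$, where
$$\Xi=\big(\Pi_\infty,\ \Pi_\infty',\ \pi(U')-\pi(U),\ u\big).$$
Here $\Pi_\infty$ and $\Pi_\infty'$ come from the *same* two-sided trajectory, with noises $U$ and $U'$.

To see this, use (5.4) to write $\Pi_\ell=\phi_\ell(k_{-\ell},(g_j)_{j>-\ell},U)$ with $\phi_\ell$ Borel. For large $\ell$, martingale convergence shows that $\Pi^s$ and $\Pi'^s$ are close in probability to
$$\phi_\ell(k_{s-\ell},(g_j)_{j>s-\ell},U)\quad\text{and}\quad\phi_\ell(k'_{s-\ell},(g_j)_{j>s-\ell},U'),$$
uniformly in $s\ge\ell$ and in $\varepsilon$. For fixed $\ell$ and small $\varepsilon$, we may replace $k'_{s-\ell}$ by $k_{s-\ell}$. This follows from Step 1 and Lusin's theorem, since the argument of $\phi_\ell$ has the same fixed law in both cases. Together with $\sigma_s-\sigma_s'\to0$, this proves the claim.

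**Step 3: matching.** By (5.4) and passage to the limit, $\tau=U'U^{-1}$ sends $\rho^{-1}\Pi_\infty$ to a multiple of $\rho^{-1}\Pi_\infty'$. The variable $\Xi$ determines these two measures and $\pi(\tau)$. By Proposition 5.2, only countably many $\tau$ are compatible with these data. Since $u'A=\tau uA$, the conditional law of $u'$ given $\Xi$ is purely atomic.

Fix $\eta>0$. There are therefore Borel maps $f_1,\dots,f_R$ into $\bar N$ such that $u'\in\{f_1(\Xi),\dots,f_R(\Xi)\}$ with probability greater than $1-\eta$. By the theorems of Lusin and Tietze, we may take them continuous.

Fix $n$. By Step 2, for small $\varepsilon$ and all large $s$, with probability greater than $1-\eta$ some index $i$ satisfies
$$d\big(f_i(\Xi_s)e^{n\lambda},u'e^{n\lambda}\big)<1.$$
Reveal such an index, or the fact that none exists, and apply (5.1). When none exists, use $d(e,u'e^{n\lambda})\le d(e,u')+Cn$. We obtain
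$$H([u'e^{n\lambda}]\mid\Xi_s)\le\log(R+1)+C(1+\eta n).$$
The mean distance from $\Theta'_{s+n}$ to $O_s'u'e^{n\lambda}$ is $o(n)$. Hence
$$H(c'_{s+n}\mid\mathcal A,O_s,O_s')\le\log(R+1)+C\eta n+o(n).\tag{6.1}$$

**Step 4: removing the noise.** For $g,\hat g\in S$, the relative entropy of the law of $gU^{-1}$ with respect to that of $\hat gU^{-1}$ is at most $C_0d(g,\hat g)$. Compare $\Theta_s,\Theta'_s$ with fixed points of their cells. It follows that, given $(\mathcal A,c_s,c_s')$, the pair $(O_s,O_s')$ carries at most $8C_0$ of information about the trajectories.

Combining this with (6.1) and (5.2) gives, for small $\varepsilon$ and all large $s$,
$$H(c_{s+n},c'_{s+n}\mid\mathcal A,c_s,c_s')\le\log(R+1)+C\eta n+o(n).$$
Summing over multiples $s$ of $n$, we get
$$\limsup_{\varepsilon\to0}r(\varepsilon)\le C\eta+\frac{\log(R+1)+o(n)}n.$$
Let $n\to\infty$, and then $\eta\to0$. ∎

**Lemma 6.2.** *We have $\inf_\varepsilon r(\varepsilon)>0$.*

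*Proof.* **Step 1: $L$ is not a product of factors $N_i$.** Suppose it is such a product, possibly empty. Since $T>0$, it omits some $N_i$. Then $(k_0,x_0L)$ determines $E^{(i)}$, so $h_*\ge h_i$. This contradicts $h_*<h_{\min}$.

**Step 2: the two projections have different fibres.** Let $\mathcal V\subset\mathcal F$ be the Zariski closure of $Lo$, and let $Q\supset LA$ be its stabilizer in $G$. We claim that $N^+\not\subset Q$.

Suppose otherwise, and take $i$ with $\mathfrak l\cap\mathfrak n_i\neq0$. This ideal contains a nonzero root vector $X\in\mathfrak g_{-\beta}$ that is central in $\mathfrak n$. By $\mathfrak{sl}_2$-theory, $\mathfrak g_{-\beta}=(\operatorname{ad}X)^2\mathfrak g_\beta$, which lies in $\operatorname{Lie}Q$. Simplicity of $\mathfrak g_i$ and the Poincaré–Birkhoff–Witt theorem give
$$\mathfrak g_i=\mathcal U(\mathfrak g)X\subset\mathcal U(\mathfrak n^+)\mathfrak g_{-\beta}\subset\operatorname{Lie}Q.$$
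So $N_io\subset\mathcal V\cap No=Lo$, that is, $N_i\subset L$. Since $\mathfrak l=\bigoplus(\mathfrak l\cap\mathfrak n_i)$, this contradicts Step 1.

Define a rational map $\psi:x\mapsto x'L$ by $k_0xo=k_0'x'o$. Suppose $\psi$ is constant on $x_0L$. With $p\in P$ as in Lemma 6.1, this gives $\mathcal V\subset p\mathcal V$, and hence $p\in Q$. The $MA$-part of $p$ is $\lim_{t\to\infty}e^{-t\lambda}pe^{t\lambda}$, so it also lies in $Q$. Therefore
$$k_0'MAN\in k_0x_0(Q\cap N^+)MAN/MAN.$$
The right side lies in a proper algebraic subset of $G/MAN$ determined by $(k_0,x_0)$. Given $(k_0,x_0)$, the law of $k_0'$ is absolutely continuous with respect to $\bar\nu$. By (F1) for the inverse walk, this event has probability zero.

Thus, for almost every fixed pair $(k_0,k_0')$, some coordinate $f=f_1/f_2$ of $\log\psi$ has a derivative along $\mathfrak l$ that does not vanish identically. By (F1), almost surely $f_2(x_0)\ne0$ and $f$ is nonconstant on $x_0L$. The degrees of the polynomials $f_1,f_2$ are bounded in terms of $G$.

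**Step 3: counting information.** If $L'\in\mathcal L$ is a proper subgroup of $L$, then $h(L')>h_*$. Otherwise, by (2.3), $x_0L'$ would be determined by $(k_0,x_0L)$, contrary to fullness. These subgroups form a compact set. So $h(L')\ge h_*+\eta_0$ for all of them, for some $\eta_0>0$.

Fix a typical pair $(k_0,k_0')$ as in Step 2. The cell $c_m'$ determines a number $\hat f_m$ with $f(x_0)-\hat f_m=O(e^{-cm})$ almost surely. Here $c>0$ depends only on $\lambda$.

Choose, independently of $(k_0,k'_0)$, a finite-dimensional $NA$-invariant space of polynomials on $N$ that contains $f_1,f_2$ and defining equations for $L$. Let $J(x)$ be its subspace of polynomials vanishing on $xL$. Consider the flag
$$Z_m=\big(J(x_0),\ J(x_0)+\mathbb R(f_1-\hat f_mf_2)\big),$$
which is determined by $(\bar x_0,c_m')$. We have $D_{m,s}=(J(e),J(e)+\mathbb R\varphi_{m,s})$, where
$$\varphi_{m,s}(z)=(f_1-\hat f_mf_2)(x_0e^{\sigma_s}ze^{-\sigma_s}).$$

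The class of $\varphi_{m,0}$ modulo $J(e)$ converges to a nonzero limit. So the class of $\varphi_{m,s}$ has norm at least a positive random constant times $e^{-C_1s}$, where $C_1$ does not depend on $(k_0,k_0')$. On the other hand, $\varphi_{m,s}(e)=O(e^{-cm})$.

Take $n_m=\lfloor cm/(2C_1)\rfloor$. Every limit $D$ is then of the form $(J(e),J(e)+\mathbb R\varphi)$, with $\varphi(e)=0$ and $\varphi|_L\ne0$. By Lemma 3.1(b), it is fixed by $A$. Its stabilizer lies in $L\cap\{\varphi=0\}$, so it is a proper subgroup of $L$.

Apply Lemma 3.2, and integrate over $(k_0,k_0')$ using Fatou's lemma. With (2.3), this gives
$$n_m(h_*+\eta_0)-o(m)\le I(\bar x_0,c_m';w_{n_m}\mid k_0,k_0')\le n_mh_*+H(c_m'\mid\mathcal A).$$
Hence $r(\varepsilon)\ge c\eta_0/(2C_1)$. ∎

Lemmas 6.1 and 6.2 contradict each other. This proves Theorem C. ∎

## 7. Proof of Theorem B

Write $\chi_i=\chi_i(\lambda)$, $o_\theta=eP_\theta$ and $\mathfrak u=\bigoplus_{\beta\in\Phi_\theta}\mathfrak g_{-\beta}$. Then $N=\exp(\mathfrak u)(N\cap P_\theta)$.

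Partition $\mathcal F_\theta$ into cells of diameter at most $e^{-m}$, each containing a ball of comparable radius. Let $\mathsf c_m$ be the cell containing the image $E_\theta$ of $E$. By (F4), $H(\mathsf c_m)/m\to\dim\nu_\theta$.

**Lower bound.** Fix a typical $k$, and put
$$Z_m=\{z\in N:\operatorname{dist}(kzo_\theta,\mathsf c_m)\le e^{-m}\}.$$
The map $v\mapsto kx_0e^vo_\theta$, $v\in\mathfrak u$, is a chart at $E_\theta$. So for large $m$ we have $x_0^{-1}Z_m=\exp(\Omega_m)(N\cap P_\theta)$, where $\Omega_m$ lies between two balls centred at $0$ with radii comparable to $e^{-m}$.

Let $s/m\to t$, where $t>0$ is none of the $1/\chi_i$. Then $D_{m,s}$ converges to
$$L_t=\exp\Big(\bigoplus_{\beta\in\Phi_\theta,\ t\beta(\lambda)>1}\mathfrak g_{-\beta}\Big)(N\cap P_\theta).$$
This belongs to $\mathcal L$, since the direct sum is an ideal of $\mathfrak n$. We have $T(L_t)=\sum_{t\chi_i<1}\chi_i$. Lemma 3.2 with $n_m=\lfloor m/\chi_1\rfloor$, together with Theorem C, gives
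$$\begin{aligned}\dim\nu_\theta&\ge\int_0^{1/\chi_1}\min\{h_{\min},T(L_t)\}\,dt\\&=\sum_{j=1}^{d_\theta}\frac{\min\{h_{\min},F_j(\lambda)\}-\min\{h_{\min},F_{j-1}(\lambda)\}}{\chi_j}=\mathrm{Ly}_\theta(h_{\min}).\end{aligned}$$

**Upper bound.** We may assume that $F_{j-1}(\lambda)\le h_\mu\le F_j(\lambda)$ for some $j$. Put $s=\lfloor m/\chi_j\rfloor$. We have $E_\theta=k_0B_sx_so_\theta$, and both $x_s$ and the $N$-part of $B_s$ are tight.

So with probability at least $1-\varepsilon$, the point $E_\theta$ lies in a set determined by $(k_0,w_s)$ that meets at most $\exp\big(\sum_i(m-s\chi_i)^++\varepsilon m\big)$ cells. There are $e^{O(m)}$ cells in all. Hence
$$H(\mathsf c_m)\le I(E;w_s)+H(\mathsf c_m\mid k_0,w_s)\le sh_\mu+\sum_{i<j}(m-s\chi_i)+o(m).$$
Dividing by $m$ gives $\dim\nu_\theta\le\mathrm{Ly}_\theta(h_\mu)$. ∎

## 8. Proof of Theorem A

By uniform regularity, the projection of $\Gamma$ to the product of the factors met by $\theta$ has finite kernel and discrete image. This projection changes neither $\Lambda_\theta^{\rm con}$ nor $\delta_\theta$. So we assume that $\theta$ meets every factor.

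### 8.1. Upper bound

This is the usual covering argument [PSW2, LL2]. Put $a=\kappa(\gamma)$. If $k$ is as in the definition of $\mathcal O_R(\gamma)$, then $d_{G/K}(\gamma K,ke^aK)\le2R$. So $\gamma^{-1}ke^a$ lies in a compact set depending only on $R$.

Split this compact set into finitely many pieces such that $g^{-1}g'\in\exp(\mathfrak b)P_\theta$ whenever $g,g'$ lie in the same piece. Here $\mathfrak b$ is the unit ball of $\mathfrak u$. This covers $\mathcal O_R(\gamma)$ by $O_R(1)$ sets of the form $k\exp(\operatorname{Ad}(e^a)\mathfrak b)o_\theta$. Hence, for $r\in[j-1,j]$,
$$\mathcal O_R(\gamma)\text{ is covered by }O_R\big(e^{r\chi_j(a)-F_r(a)}\big)\text{ balls of radius }e^{-\chi_j(a)}.\tag{8.1}$$

Suppose $\sum_\gamma e^{-F_r(\kappa(\gamma))}<\infty$. By (8.1), the points lying in infinitely many $R$-shadows have zero $r$-dimensional Hausdorff measure. Thus $\dim_H\Lambda_\theta^{\rm con}\le\delta_\theta(\Gamma)$.

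If $\Gamma$ is Anosov, the Morse lemma [KLP] gives an $R$ with the following property: every point of $\Lambda_\theta$ lies in $\mathcal O_R(\gamma)$ for all $\gamma$ on some geodesic ray from $e$ in $\Gamma$. Along such a ray, $\chi_j\circ\kappa$ tends to infinity with bounded increments. So the shadows with $\chi_j(\kappa(\gamma))\in[m,m+C]$ cover $\Lambda_\theta$. By (8.1), $\Lambda_\theta$ is covered by $O(e^{rm})$ balls of radius $e^{-m}$. Hence $\overline{\dim}_B\Lambda_\theta\le\delta_\theta(\Gamma)$.

### 8.2. Lower bound

We first record an observation. Suppose that $\gamma=kxe^ay$, where $k\in K$, $a\in\mathfrak a^+$, and $x,y$ lie in a fixed compact subset of $G$. Write $kx=k'p$ with $k'\in K$ and $p\in AN^+$. Then $e^{-a}pe^a$ is bounded. Therefore
$$k'o=kxo\quad\text{and}\quad d_{G/K}(\gamma K,k'e^aK)=O(1).\tag{8.2}$$

Apply this to (2.1) at times when $x_s$ returns to a compact set. It shows that $\nu_\theta(\Lambda_\theta^{\rm con})=1$ for every finitely supported Zariski dense $\mu$ on $\Gamma$.

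Fix $0<r<r'<\delta_\theta(\Gamma)$. By Theorem B, it now suffices to find such a $\mu$ with $h_{\min}\ge F_r(\lambda)$. This is a variational principle of the kind proved in [JLPX, LL2] for Anosov subgroups of $\mathrm{SL}_d(\mathbb R)$. We give a direct proof in our generality.

**Many elements with nearly equal Cartan projections.** The series diverges at $r'$. Cut $\mathfrak a^+$ into unit cubes. The number of cubes grows polynomially, while $F_{r'}-F_r\ge(r'-r)\chi_1$ grows linearly on $\kappa(\Gamma)$. So there are $c>0$, vectors $a_n\in\mathfrak a^+$ with $|a_n|\to\infty$, and finite sets $\Gamma_n\subset\Gamma$ such that
$$\kappa(\gamma)=a_n+O(1)\ \ (\gamma\in\Gamma_n),\qquad\log\#\Gamma_n\ge F_r(a_n)+c|a_n|.\tag{8.3}$$

**Smoothing.** The group $\Gamma$ has a finitely generated Zariski dense subgroup, so it carries a finitely supported Zariski dense measure $\mu_0$. Fix $\varepsilon>0$. There are an integer $j\ge2$ and a compact set $\Omega\subset N$ such that $\mu'=\frac1j\sum_{i=0}^{j-1}\mu_0^{*i}$ satisfies
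$$\mu'\{g:lgz\in\Omega o\}\ge1-\varepsilon\qquad\text{for all }l\in K,\ z\in\mathcal F.$$
Indeed, if this failed, we could let $j\to\infty$ and let $\Omega$ exhaust $N$. In the limit, a translate of the $\mu_0$-stationary measure would charge $\mathcal F\setminus No$, contrary to (F1).

Let $\mu$ be the law of $\gamma g$, where $\gamma$ is uniform in $\Gamma_n$ and $g$ is independent with law $\mu'$. This measure is Zariski dense, since its support contains $\gamma$ and $\gamma\operatorname{supp}\mu_0$. Let $z$ be independent with the $\mu$-stationary law, so that we may take $E=\gamma gz$.

Write $\gamma=ke^al$ with $a=\kappa(\gamma)$ and $k,l\in K$. With probability at least $1-\varepsilon$ we have $lgz=xo$ for some $x\in\Omega$. Call this the good event. On it, $x'=e^axe^{-a}$ is bounded in terms of $\varepsilon$.

**The Lyapunov vector.** On the good event,
$$\sigma(\gamma,gz)=a+\sigma(x',o)-\sigma(x,o)=a_n+O_\varepsilon(1).$$
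In all cases $|\sigma(\gamma,gz)|\le|a|$. By (F2) and the cocycle identity,
$$\lambda=a_n+O(\varepsilon|a_n|)+O_\varepsilon(1).\tag{8.4}$$

**The entropy.** On the good event, $\gamma=kx'e^ax^{-1}l$ and $E=kx'o$. By (8.2), $E^{(i)}$ then determines the orbit point of $\gamma$ in the symmetric space of $G_i$, up to distance $O_\varepsilon(1)$.

Since $\theta$ meets $G_i$, uniform regularity and discreteness leave only $O_\varepsilon(1)$ possibilities for $\gamma$. Therefore
$$h_i=I(\gamma g;E^{(i)})\ge I(\gamma;E^{(i)})\ge(1-\varepsilon)\log\#\Gamma_n-O_\varepsilon(1).\tag{8.5}$$

The function $F_r$ is Lipschitz. Choose $\varepsilon$ small, and then $n$ large. Equations (8.3)–(8.5) give $h_{\min}\ge F_r(\lambda)$. Thus $\dim_H\Lambda_\theta^{\rm con}\ge\dim\nu_\theta\ge r$. Letting $r\uparrow\delta_\theta(\Gamma)$ proves Theorem A. ∎

## References

[BJ] C. Bishop, P. Jones, *Hausdorff dimension and Kleinian groups*, Acta Math. 179 (1997).

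[BQ1] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).

[BQ2] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[D] L. Dufloux, *Hausdorff dimension of limit sets*, Geom. Dedicata 191 (2017).

[EK] M. Einsiedler, A. Katok, *Rigidity of measures: the high entropy case and non-commuting foliations*, Israel J. Math. 148 (2005).

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[HS] M. Hochman, B. Solomyak, *On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products*, Invent. Math. 210 (2017).

[JLPX] Y. Jiao, J. Li, W. Pan, D. Xu, *On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: variational principles and applications*, arXiv:2311.10262.

[K] V. Kaimanovich, *The Poisson formula for groups with hyperbolic properties*, Ann. of Math. 152 (2000).

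[KLP] M. Kapovich, B. Leeb, J. Porti, *Anosov subgroups: dynamical and geometric characterizations*, Eur. J. Math. 3 (2017); *A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings*, Geom. Topol. 22 (2018).

[L] F. Ledrappier, *Poisson boundaries of discrete groups of matrices*, Israel J. Math. 50 (1985).

[LL1] F. Ledrappier, P. Lessa, *Exact dimension of Furstenberg measures*, arXiv:2105.11712.

[LL2] F. Ledrappier, P. Lessa, *Dimension gap and variational principle for Anosov representations*, arXiv:2310.13465.

[LPX] J. Li, W. Pan, D. Xu, *On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications*, arXiv:2311.10265.

[LPZ] J. Li, W. Pan, Z. Zhang, *Dimension of affine iterated function systems on $\mathbb R^d$*, arXiv:2610.15485.

[MV] V. Magnani, D. Vittone, *An intrinsic measure for submanifolds in stratified groups*, J. Reine Angew. Math. 619 (2008).

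[PS] B. Pozzetti, A. Sambarino, *Metric properties of boundary maps, Hilbert entropy and non-differentiability*, arXiv:2310.07373.

[PSW1] B. Pozzetti, A. Sambarino, A. Wienhard, *Conformality for a robust class of non-conformal attractors*, arXiv:1902.01303.

[PSW2] B. Pozzetti, A. Sambarino, A. Wienhard, *Anosov representations with Lipschitz limit set*, arXiv:1910.06627.

[R] A. Rapaport, *Exact dimensionality and Ledrappier–Young formula for the Furstenberg measure*, Trans. Amer. Math. Soc. 374 (2021); arXiv:2007.06326.

[RR] A. Rapaport, H. Ren, *Dimension of Furstenberg measures on $\mathbb{CP}^1$*, arXiv:2511.00729.

[St] G. Stamatiou, *The critical exponent of the Falconer functional for Anosov representations*, arXiv:2608.17912.

[Su] D. Sullivan, *The density at infinity of a discrete group of hyperbolic motions*, Publ. Math. IHÉS 50 (1979).

[W] M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, preprint, 2025.

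[Y] Z. Yao, *Hausdorff dimension of Anosov subgroups' limit sets with special self-affine complexity*, arXiv:2604.18365.
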